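# Timelike, null and spacelike completeness of closed Lorentzian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Romero and Sánchez conjectured in 1993 that a null complete closed Lorentzian manifold is geodesically complete. We prove this in dimension two and disprove it in every dimension $n\ge3$. For $n\ge 3$, all eight combinations of timelike, null and spacelike completeness occur on closed manifolds, and completeness is not a conformal invariant. We also prove that a closed Lorentzian manifold globally conformal to one of constant curvature, or to a locally symmetric one, is complete. This answers a question of Sánchez.

## 1. Introduction

Manifolds are connected and metrics are $C^\infty$. A Lorentzian manifold is *timelike*, *null* or *spacelike complete* if all maximal geodesics of that type are defined on $\mathbb R$.

On noncompact manifolds these three properties are independent, by examples of Kundt, Geroch and Beem; see [BEE]. On a closed manifold, null completeness depends only on the conformal class [CS, §2.3]. We consider three problems about closed manifolds.

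1. Does null completeness imply completeness? Romero and Sánchez conjectured that it does [RS1]; see also [Me, §1.2]. More generally, is there any implication among the three types [CS, §3.1]?
2. Is completeness a conformal invariant? See [CS].
3. Is a Lorentzian metric globally conformal to one of constant curvature complete [Sa, §4.4]?

### Previous results

- Lafuente López proved that the three types are equivalent for locally symmetric metrics [La].
- Romero and Sánchez proved that a closed manifold with a timelike conformal Killing field is complete [RS2].
- Carrière and Rozoy proved the conjecture generically among $2$-tori having a null foliation by circles, but suggested that some $2$-torus is a counterexample [CR]; see the accounts in [CS, Me].
- Mehidi proved that null completeness implies completeness for surfaces of bounded curvature that carry a complete Killing field [Me].
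- Closed Lorentzian manifolds are complete if they are flat (Carrière [Ca]), of constant curvature (Klingler [Kl]), or locally symmetric (Allout and Hanounah [AH], completing work of several authors).

To my knowledge, no closed example separating any two of the three types was known.

### New results

**Theorem 1.** *Let $M$ be a closed manifold of dimension $n\ge3$ with a smooth circle action without fixed points, for example a torus or an odd-dimensional sphere.*

*(a) For every subset $\mathcal S\subset\{\text{timelike},\text{null},\text{spacelike}\}$ there is a Lorentzian metric on $M$ which has incomplete geodesics of exactly the types in $\mathcal S$.*

*(b) There is a complete Lorentzian metric $g$ on $M$ such that every $\mathcal S\subset\{\text{timelike},\text{spacelike}\}$ is realized by metrics $\Omega g$ with $\Omega$ arbitrarily $C^\infty$-close to $1$.*

*All these metrics are invariant under the action, and its generator is everywhere timelike or null.*

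**Theorem 2.** *On a Lorentzian surface of bounded Gauss curvature, the three types of completeness are equivalent. In particular, on closed surfaces they are equivalent and conformally invariant.*

Thus the Romero–Sánchez conjecture holds exactly in dimension two, and so does the conformal invariance of completeness.

Let $\phi$ and $\omega$ be the canonical form and the Levi-Civita connection form on the orthonormal frame bundle $\mathcal P$. A metric is *b-complete* if the Riemannian metric $|\phi|^2+|\omega|^2$ on $\mathcal P$, defined using Euclidean norms, is complete [Sch].

**Theorem 3.** *Let $(M,g_0)$ be a closed Lorentzian manifold which is b-complete or locally symmetric. Then every metric conformal to $g_0$ is geodesically complete.*

The examples in Theorem 1 are not real analytic. We make no claim about analytic counterexamples.

### Method

For Theorem 1 we borrow an idea from Marugame's study of conformal geodesics through the Fefferman metric [Ma]. No result from CR geometry is needed.

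The idea is to identify a family of curves with the projections of the null geodesics of a circle-invariant metric. These projections are sorted by the constant $g(K,\dot\gamma)$, where $K$ generates the action. When $K$ is null and this constant is nonzero, they are geodesics of a Kropina metric, as in [CMMM]. We apply this reduction to geodesics of all three types at once. The causal type then becomes a parameter in a planar system, and we design that system to blow up for exactly one value of the parameter.

For Theorems 2 and 3 we compute with $(\phi,\omega)$ on the frame bundle. A conformal change alters $\omega$ by a term $d\Upsilon\wedge\phi$, so it does not affect rotations normal to a curve. In [Ma] this underlies the conformal invariance of the Fefferman metric and of total torsion. Here it gives Theorem 3. The structure equations for the same forms give Theorem 2.

## 2. The metrics and their reduction

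### Auxiliary functions

Write $\mathbb T=\mathbb R/2\pi\mathbb Z$. Put $\Phi(u)=e^{-1/u}$ for $u>0$ and $\Phi(u)=0$ for $u\le0$. Then $\Phi'(u)=\Phi(u)/u^2$ for $u>0$. It follows that $\Phi$ is convex on $(-\infty,\frac12]$, that $\Phi'\le C\sqrt\Phi$, and that
$$
\frac{\Phi(u)}{\Phi(\rho)}\le\frac{\Phi'(u)}{\Phi'(\rho)}\le1
\qquad\text{if } u\le\rho,\quad 0<\rho\le\tfrac12. \tag{1}
$$

Choose a smooth $\psi:\mathbb T\to[-1,1]$ which vanishes only at $0$ and $\pi$, equals $x$ for $|x|\le\frac12$, and satisfies $\psi(\pi-x)=\psi(x)$. Define
$$
f(x,y)=\Phi\big(y^3-\psi(x)\big)+\Phi(-2-y).
$$
The two terms have disjoint supports, so $0\le f<1$. Also $f>0$ for $|y|>2$.

Choose a smooth $\beta:\mathbb R\to[0,1]$ supported in $(-3,-\frac12)$ and equal to $1$ on $[-2,-1]$. Let $\delta_j=8^{-j}$. For $i=0,1,2$ and $|x|\le\pi/2$, put
$$
S_i(x)=\frac1{20}\sum_{j\ge1,\ j\equiv i\ (\mathrm{mod}\ 3)}e^{-1/\sqrt{\delta_j}}\,\beta(x/\delta_j).
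$$
Extend $S_i$ to $\mathbb T$ by $S_i(\pi-x)=S_i(x)$. The summands for different $j$ have disjoint supports. Their amplitudes decay faster than every power of $\delta_j$, so $S_i$ is smooth. Set
$$
A=S_0-S_1,\qquad B=S_2 .
$$
Every function $F=c_1A+c_2B$ with $c_2\ge0$ and $(c_1,c_2)\ne(0,0)$ has the following property.

> **(P)** There is $c_0>0$ such that, for some sequence of numbers $\delta\downarrow0$, we have $F\ge c_0e^{-1/\sqrt\delta}$ on $[-2\delta,-\delta]$.

### The local model

Let $U=\mathbb T\times(-5,5)\times\mathbb T^{n-3}\times\mathbb T$, with coordinates $(x,y,z,s)$, and put $K=\partial_s$. Write covectors as $p\,dx+\eta\,dy+l\cdot dz+k\,ds$. For $|\alpha|\le1$ define a metric by its dual quadratic form
$$
g_\alpha^{-1}=fp^2-2kp+\eta^2+2\alpha yA(x)\,k^2+\big(1+2yB(x)\big)|l|^2. \tag{2}
$$
The $(p,k)$ block has determinant $2\alpha yAf-1<0$, and the rest is positive definite. So $g_\alpha$ is Lorentzian. Moreover
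$$
g_\alpha(K,K)=-\frac{f}{1-2\alpha yAf}\le0,
$$
with strict inequality for $|y|>2$.

Fix a cutoff $0\le\chi(y)\le1$ supported in $(-4,4)$ and equal to $1$ on $[-3,3]$. For $|\lambda|\le1$ put
$$
\Omega_\lambda=1+2\lambda y\chi(y)A(x)\in[\tfrac12,\tfrac32].
$$

### The global metrics

Let $M$ be as in Theorem 1. After dividing by a finite kernel, the action is effective. It then has a free orbit, with an invariant neighbourhood $D^{n-1}\times\mathbb T$. The torus $\mathbb T^{n-2}$ embeds as a two-sided hypersurface in any $(n-1)$-ball. Hence $M$ contains three disjoint invariant copies $U_1,U_2,U_3$ of $U$, on which the generator $K$ is $\partial_s$.

Given $\boldsymbol\alpha\in[-1,1]^3$, put $g_{\alpha_i}$ on $U_i$. On any invariant open set, the involution
$$
g\longmapsto g-2\,\frac{g(K,\cdot)^2}{g(K,K)}
$$
exchanges invariant Lorentzian metrics for which $K$ is timelike with invariant Riemannian metrics. Apply it on each $U_i\cap\{|y|>2\}$, use $\chi$ to patch with an invariant Riemannian metric on $M$, and apply it again. We obtain an invariant Lorentzian metric $g_{\boldsymbol\alpha}$ on $M$. It equals $g_{\alpha_i}$ on $W_i=U_i\cap\{|y|<3\}$, and $K$ is timelike on the compact set $M\setminus\bigcup W_i$.

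For $\boldsymbol\lambda\in[-1,1]^3$, let $\Omega$ equal $\Omega_{\lambda_i}$ on $U_i$ and $1$ elsewhere. Put $g_{\boldsymbol\alpha,\boldsymbol\lambda}=\Omega g_{\boldsymbol\alpha}$. Along its geodesics, the quantities
$$
E=g_{\boldsymbol\alpha,\boldsymbol\lambda}(\dot\gamma,\dot\gamma),\qquad k=g_{\boldsymbol\alpha,\boldsymbol\lambda}(K,\dot\gamma)
$$
are constant.

**Proposition 4.** *Every geodesic of $g_{\boldsymbol\alpha,\boldsymbol\lambda}$ with $k=0$ is complete. For $e\in\mathbb R$, there is an incomplete geodesic with $k\neq0$ and $E/k^2=e$ if and only if $\alpha_i=\lambda_ie$ for some $i$.*

**Proof of Theorem 1 from Proposition 4.** Let $0<\varepsilon\le1$. The copy $U_i$ contributes incomplete geodesics as follows.

| $(\alpha_i,\lambda_i)$ | incomplete geodesics |
|---|---|
| $(1,0)$ | none |
| $(1,-\varepsilon)$ | timelike only |
| $(1,\varepsilon)$ | spacelike only |
| $(0,\varepsilon)$ | null only |

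Three copies realize any $\mathcal S$, which proves (a). For (b), take $g=g_{(1,1,1)}$, use the first three rows, and let $\varepsilon\to0$. ∎

### Reduction to a planar system

Suppose a geodesic is inextendible at a finite value of its affine parameter. Its momentum then eventually leaves every compact subset of $T^*M$. Over $M\setminus\bigcup W_i$, the covectors with given $E$ and $k$ form a compact set, because $K$ is timelike there. So the geodesic eventually stays in one $W_i$, where $l$ is also constant. We drop the index $i$.

In $W$, geodesics with the given value of $E$ are the trajectories of the Hamiltonian $\frac12(g_\alpha^{-1}-E\Omega)$ on its zero level. If $t$ is the time of this flow, the affine parameter is $\int\Omega\,dt$. Thus one parameter has finite range exactly when the other does. The Hamiltonian equals $\frac12fp^2-kp+\frac12\eta^2+V$, where
$$
V=yF(x)+c,\qquad F=(\alpha k^2-\lambda E)A+|l|^2B,\qquad c=\tfrac12(|l|^2-E). \tag{3}
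$$
The equations are
$$
\dot x=fp-k,\quad \dot y=\eta,\quad
\dot p=-\tfrac12f_xp^2-yF'(x),\quad
\dot\eta=-\tfrac12f_yp^2-F(x), \tag{4}
$$
$$
fp^2+\eta^2=2kp-2V. \tag{5}
$$
The coordinates $z$ and $s$ are recovered by integration.

For $k=1$, near $\{f=0\}$, these equations describe the projected null geodesics of the dual metric $fp^2-2kp+\eta^2+2Vk^2$. Where $f=0$, that metric has the Fefferman form $dy^2+2\theta\cdot\sigma$, with $\theta=-dx$ and $\sigma=ds+V\,dx$. The causal type of the original geodesic enters only through $V$.

Call a solution of (4)–(5) on $[0,T)$ a *blow-up solution* if $T<\infty$, $|y|<3$, and $|p|+|\eta|\to\infty$ as $t\to T$. Incomplete ends of geodesics correspond to blow-up solutions.

**Proposition 5.** *Let $c\in\mathbb R$, and let $F$ be a smooth function on $\mathbb T$ with $F(\pi-x)=F(x)$.*

*(i) If $k=0$, there is no blow-up solution.*

*(ii) If $k=\pm1$ and $F\equiv0$, there is a blow-up solution.*

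*(iii) If $k=\pm1$ and $F$ has property (P), there is no blow-up solution.*

This implies Proposition 4. Indeed, if $k\ne0$, rescale the affine parameter so that $|k|=1$ and $E=e$. The function $F$ in (3) vanishes identically when $l=0$ and $\alpha=\lambda e$. In all other cases it has property (P).

## 3. Proof of Proposition 5

The substitution $(x,p,k)\mapsto(\pi-x,-p,-k)$ preserves (4)–(5), so we may assume $k\in\{0,1\}$. The function $V$ is bounded. By (5), every blow-up solution therefore has $|p|\to\infty$.

Constants $C$ and $O(\cdot)$ may depend on the solution. They do not depend on time, or on the index $j$ and the scale $\delta$ used below.

**Proof of (i).** By (5), $fp^2\le C$. Since $|f_x|\le C\sqrt f$, we get $|\dot p|\le C|p|+C$. So $p$ stays bounded on finite intervals.

**Proof of (ii).** We have $f_y(x,0)=0$, so we may take $y=\eta=0$. Then $f=\Phi(-x)$ near $x=0$. Start at a sufficiently small $x<0$ and set
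$$
\dot x=\sqrt{1-2c\,\Phi(-x)},\qquad p=\frac{1+\dot x}{\Phi(-x)} .
$$
This satisfies (5) and the equation for $\dot x$. Differentiating (5) gives the equation for $\dot p$. The coordinate $x$ reaches $0$ in finite time, and $p\to\infty$.

**Proof of (iii).** The following picture may help. A fast particle bounces between the fixed wall $y=-2$ and the moving wall $y^3=\psi(x)$. We show that bouncing cannot give it infinite momentum in finite time. Its only alternative is to balance at the inflection point $y=0$ of the moving wall, as in (ii), and the force $F$ prevents that.

Suppose a blow-up solution exists, with $k=1$. By (5),
$$
p\to+\infty,\qquad \eta^2\le2p+C,\qquad 0\le fp\le2+o(1).
$$
Thus $f\to0$, $\dot x$ is bounded, and $x$ has a limit $x_*$. We freely discard initial time intervals. Put
$$
u=y^3-\psi(x),\qquad N=\tfrac12\Phi'(u)p^2\ge0 .
$$
Then
$$
\dot p=\psi'(x)N+O(1),\qquad
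\dot\eta=-3y^2N+\tfrac12\Phi'(-2-y)p^2-F(x). \tag{6}
$$

### Step 1. The limit is $x_*=0$.

If $x_*=\pi$, then eventually $\psi'(x)=-1$. Hence $\dot p\le C$, which is impossible.

Suppose $\psi(x_*)\ne0$, and put $y_*=\psi(x_*)^{1/3}\in[-1,1]\setminus\{0\}$. Choose a smooth function $\zeta(y)$ which equals $1/(3y^2)$ near $y_*$ and vanishes for $y\le-2$.

Since $\Phi(u)\to0$, at all sufficiently late times with $N>0$ the number $u$ is small and positive, so $y$ is near $y_*$. Thus eventually $(1-3y^2\zeta(y))N=0$. By (6), the function $I=p+\psi'(x)\zeta(y)\eta$ satisfies
$$
\dot I=\psi''\dot x\,\zeta\eta+\psi'\zeta'\eta^2+O(1)=O(p).
$$
Also $I=p+O(\sqrt p)$. Gronwall's inequality now bounds $p$, a contradiction.

So $x_*=0$. From now on $|x|<\frac12$, $u=y^3-x$, and $\dot p=N+O(1)$.

### Step 2. A monotone quantity.

Let $V_0=\sup_{|y|\le3}|V|$. Since $T<\infty$, we can choose a primitive $P$ of $N$ with
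$$
V_0\le p-P\le C .
$$
The function $P$ is nondecreasing and tends to infinity, so we may assume it is as large as we wish. In particular, we assume
$$
|\eta|\le2\sqrt P,\qquad r:=p/P\in[1,\sqrt2].
$$
By (5), $fP\le 2(p+V_0)(p-V_0)/p^2\le2$. Define $\rho=1/\log(P/2)$, and assume $\rho\le\frac13$. Then $\Phi(\rho)=2/P\ge f$, so
$$
u\le\rho,\qquad -2-y\le\rho .
$$
Differentiating $\Phi(\rho)=2/P$ gives $\dot\rho=-r^2\Phi'(u)/\Phi'(\rho)$. By (1),
$$
-2\le\dot\rho\le-r^2\,\frac{\Phi(u)}{\Phi(\rho)} . \tag{7}
$$
As $\rho\to0$, the left inequality gives $\rho\le2(T-t)$. Hence
$$
p\ge P\ge\exp\frac1{2(T-t)} . \tag{8}
$$

When $-2\le y\le-1$ we have $f=0$, and so $\eta\ne0$ by (5). In particular, the times at which $y=-1$ are isolated, and $y+1$ changes sign at each of them.

Define the continuous, piecewise smooth function
$$
D=x+\rho+\frac{\min(y+1,0)\,\eta}{4P}.
$$

*Where $y>-1$,* we have $f=\Phi(u)$. Put $\mu=fP/2=\Phi(u)/\Phi(\rho)\in[0,1]$. Then $\dot x=2\mu r-1$, and (7) gives
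$$
\dot D\le\mu(2r-r^2)-1\le0 .
$$

*Where $y<-1$,* we have $N=0$, so $P$ and $\rho$ are locally constant. Here $f=\Phi(w)$ with $w=-2-y\le\frac13$. Thus $|y+1|\,\Phi'(w)\ge8f$, and (6) gives
$$
\frac{d}{dt}\big((y+1)\eta\big)\le\eta^2-4fp^2+C\le2P-4fp^2+C.
$$
Since $p\ge P$ and $P$ is large,
$$
\dot D\le fp-1+\frac12-\frac{fp^2}{P}+\frac CP\le-\frac13 . \tag{9}
$$

So $D$ is nonincreasing. It tends to $0$ as $t\to T$, and therefore $D\ge0$.

### Step 3. Eventually $y>-1$.

If eventually $y<-1$, then $P$ is eventually constant, which is impossible. It remains to exclude infinitely many crossings of $y=-1$.

Suppose these occur at $t_1<t_1'<t_2<t_2'<\cdots\to T$, with $y>-1$ on $J_j=(t_j,t_j')$ and $y<-1$ on $(t_j',t_{j+1})$. Put
$$
P_j=P(t_j')=P(t_{j+1}),\qquad D_j=D(t_j').
$$
During $(t_j',t_{j+1})$, the coordinate $y$ must pass below $-2$ in order to turn around. It therefore travels a distance at least $2$, at speed at most $2\sqrt{P_j}$. By (9),
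$$
D_j\ge D_j-D_{j+1}\ge\frac1{3\sqrt{P_j}} . \tag{10}
$$

We claim that, for $j\ge2$,
$$
P_j-P_{j-1}=\int_{J_j}N\,dt\le C\sqrt{P_j}\;D_j^{-2/3}. \tag{11}
$$

On $J_j$ we have $\dot\eta=-3y^2N-F$ and $|\eta|\le2\sqrt{P_j}$. Since $N\ge0$, integration gives
$$
\int_{J_j}y^2N\,dt+\int_{J_j}|\dot\eta|\,dt\le C\sqrt{P_j}. \tag{12}
$$
Let $h=(D_j/2)^{1/3}\in(0,1)$. By (12), the times with $|y|\ge h$ contribute at most $C\sqrt{P_j}\,h^{-2}$ to the integral in (11).

At times in $J_j$ with $|y|<h$, we have
$$
\rho-u=D-y^3\ge D_j-h^3=h^3 .
$$
Convexity of $\Phi$ gives $h^3\Phi'(u)\le\Phi(\rho)-\Phi(u)=2/P-f$. Multiplying by $p^2$ and using (5),
$$
2h^3N\le\frac{2p^2}{P}-fp^2=\eta^2+2r(p-P)+2V\le\eta^2+C .
$$
Let $\bar y=\max(-h,\min(y,h))$. Integration by parts and (12) give
$$
\int_{J_j\cap\{|y|<h\}}\eta^2\,dt
=\big[\bar y\eta\big]_{t_j}^{t_j'}-\int_{J_j}\bar y\,\dot\eta\,dt\le Ch\sqrt{P_j}.
$$
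So these times contribute at most $C\sqrt{P_j}\,h^{-2}+Ch^{-3}$. By (10), $h^{-3}\le6\sqrt{P_j}\le6\sqrt{P_j}\,h^{-2}$. This proves (11).

Combining (10) and (11),
$$
0\le1-\frac{P_{j-1}}{P_j}\le C\,(D_j-D_{j+1})\,D_j^{-2/3}\le 3C\big(D_j^{1/3}-D_{j+1}^{1/3}\big).
$$
The right side is summable. Hence $\prod_j(P_{j-1}/P_j)>0$, so $P_j$ is bounded. This contradicts $P\to\infty$.

### Step 4. Using property (P).

We may now assume $y>-1$ throughout, so that
$$
\ddot y=-3Ny^2-F(x)\le C. \tag{13}
$$
In particular $\eta\le C$. For $t<t'<T$, (13) also gives
$$
-6\le y(t')-y(t)\le\eta(t)(t'-t)+C.
$$
Letting $t'\to T$, we obtain $|\eta(t)|\le C/(T-t)$.

By (8), $\eta^2/p\to0$. Then (5) gives $fp\to2$, so $\dot x\to1$ and $x(t)/(T-t)\to-1$. Also, eventually $0<u\le\frac13$ and $N=fp^2/(2u^2)\ge p$.

Take a small $\delta$ as in (P), and let $J=[T-\frac74\delta,\,T-\frac54\delta]$. On $J$ we have $x\in[-2\delta,-\delta]$. Therefore, by (P) and (8),
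$$
F(x)\ge F_0:=c_0e^{-1/\sqrt\delta},\qquad 3N\ge\Lambda:=e^{1/(4\delta)} .
$$
By (13), $\Lambda y^2+F_0\le-\ddot y$ on $J$.

We finish with the standard test-function argument; compare [MP]. Let $\varphi(t)=\sin^4\big(\pi(t-\min J)/|J|\big)$. Both $\varphi$ and $\dot\varphi$ vanish at the ends of $J$. Also $|\ddot\varphi|\le C\delta^{-2}\sqrt\varphi$ and $\int_J\varphi\,dt=\frac38|J|$. Hence
$$
\int_J(\Lambda y^2+F_0)\varphi\,dt\le-\int_Jy\ddot\varphi\,dt
\le\int_J\Lambda y^2\varphi\,dt+\frac{C|J|}{\Lambda\delta^4}.
$$
It follows that $\Lambda F_0\delta^4\le C$, that is,
$$
c_0\,\delta^4\exp\Big(\frac1{4\delta}-\frac1{\sqrt\delta}\Big)\le C .
$$
This fails as $\delta\to0$. The contradiction proves (iii), and with it Propositions 4 and 5 and Theorem 1. ∎

## 4. Surfaces: proof of Theorem 2

On the orthonormal frame bundle $\mathcal P$ of a Lorentzian surface, write the connection form as $\omega\mathsf J$, where $\omega$ is now scalar and $\mathsf J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The structure equations are
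$$
d\phi=-\omega\wedge\mathsf J\phi,\qquad d\omega=\kappa\,\phi^1\wedge\phi^2 .
$$
Here $\kappa$ is the Gauss curvature up to sign, so it is bounded.

For $\xi\in\mathbb R^{1,1}$, let $X_\xi$ be the vector field on $\mathcal P$ with $\phi(X_\xi)=\xi$ and $\omega(X_\xi)=0$. Its integral curves are the parallel frames along geodesics whose velocity has components $\xi$. So completeness of one causal type means that $X_\xi$ is complete for all $\xi$ of that type.

Assume this holds for one type, and choose a basis $\xi_1,\xi_2$ of $\mathbb R^{1,1}$ consisting of vectors of that type. For any $b\in\mathcal P$, the map
$$
\Psi(u,v)=\exp(vX_{\xi_2})\exp(uX_{\xi_1})\,b
$$
is defined on all of $\mathbb R^2$. We can write
$$
\Psi^*\phi=Y\,du+\xi_2\,dv,\qquad\Psi^*\omega=h\,du,
$$
with $Y(u,0)=\xi_1$ and $h(u,0)=0$. The structure equations become
$$
\partial_vY=h\,\mathsf J\xi_2,\qquad\partial_vh=-\kappa\det(Y,\xi_2).
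$$
This is a linear system in $v$ whose coefficients are bounded independently of $u$ and $b$. Hence there are $v_0,C>0$, independent of $u$ and $b$, such that the following holds for $|v|\le v_0$: we have $|h|\le1$, and the matrix $\Theta$ with columns $Y,\xi_2$ is invertible with $\|\Theta^{-1}\|\le C$.

Put $\widetilde\Psi(u,v,w)=\Psi(u,v)\,e^{w\mathsf J}$. Then
$$
\widetilde\Psi^*\phi=e^{-w\mathsf J}\,\Theta\binom{du}{dv},\qquad\widetilde\Psi^*\omega=h\,du+dw .
$$
Now let $\xi$ be arbitrary. The map $\widetilde\Psi$ sends the solution of
$$
\binom{\dot u}{\dot v}=\Theta^{-1}e^{w\mathsf J}\xi,\qquad\dot w=-h\dot u,\qquad(u,v,w)(0)=0
$$
to the integral curve of $X_\xi$ through $b$. On the box $|u|,|w|\le1$, $|v|\le v_0$, the right side is bounded independently of $b$.

Thus there is $\tau>0$ such that every integral curve of $X_\xi$ exists on $(-\tau,\tau)$. Iterating, $X_\xi$ is complete. So the surface is complete.

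On a closed surface the curvature is bounded and null completeness is conformally invariant. This gives the last assertion. ∎

## 5. Conformal changes: proof of Theorem 3

By definition, b-completeness is equivalent to the following statement: every smooth curve $b:[0,T)\to\mathcal P$ with $T<\infty$ and with $\phi(\dot b)$, $\omega(\dot b)$ bounded has a limit at $T$. This property passes to and from covering spaces.

### The locally symmetric case reduces to the b-complete case

A closed locally symmetric Lorentzian manifold is geodesically complete [AH, Theorem 1.1]. For constant curvature this is the theorem of [Ca, Kl]. Its universal cover is therefore a symmetric space. We recall why a symmetric space is b-complete.

Let $b(t)$ be a curve as above. The solution of $\dot L=-\omega(\dot b)L$ with $L(0)=1$ converges in the Lorentz group. Replacing $b$ by $bL$, we may assume $\omega(\dot b)=0$.

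Let $G$ be the isometry group. Use $b(0)$ to identify $\mathbb R^n$ with the space of infinitesimal transvections at the base point of $b(0)$. Transvections realize parallel transport, and $G$ preserves $\phi$ and $\omega$. Hence $b(t)=q(t)b(0)$, where $q^{-1}\dot q=\phi(\dot b)$ and $q(0)=1$. The curve $q$ has bounded speed for a left-invariant Riemannian metric on $G$. So $q$ converges, and so does $b$.

### The b-complete case

Let $g_0=e^{2\Upsilon}g$ be b-complete. After passing to a double cover if necessary, choose a $g$-unit timelike vector field $Z$. Let $|\cdot|$ be the norm of the Riemannian metric $g+2g(Z,\cdot)^2$.

Suppose $\gamma:[0,T)\to M$ is an inextendible $g$-geodesic with $T<\infty$. Put $v=\dot\gamma$ and $E=g(v,v)$. Then $|v|\to\infty$. We will construct a $g_0$-frame along $\gamma$ on which $\phi$ and $\omega$ are bounded.

Near $T$, write $v=a_0Z+a_1\nu$, where $\nu\perp Z$ is a unit vector and $a_1>0$. We have $a_1^2-a_0^2=E$. After replacing $Z$ by $-Z$ if necessary, both $a_0$ and $a_1$ are positive and comparable to $|v|$. Define
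$$
m=\frac{\nu-Z}{a_0+a_1},\qquad\ell=v-\frac E2\,m .
$$
These vectors are null, $|m|$ is bounded, and
$$
g(\ell,m)=g(v,m)=1,\qquad g(v,\ell)=E/2.
$$

Choose an orthonormal frame $e_1,\dots,e_{n-2}$ of $\{Z,\nu\}^\perp=\{\ell,m\}^\perp$ which is parallel for the induced connection. Thus $|e_i|=1$ and $g(\nabla_te_i,e_j)=0$.

The equation $\nabla_tv=0$ gives $a_0\,g(\nabla_tZ,e_i)+a_1\,g(\nabla_t\nu,e_i)=0$. Since $|\nabla_tZ|\le C|v|$, we obtain
$$
g(\nabla_tm,e_i)=-\frac{g(\nabla_tZ,e_i)}{a_1}=O(1).
$$
Since $\nabla_t\ell=-\frac E2\nabla_tm$, we also have
$$
g(\nabla_t\ell,e_i)=O(1),\qquad g(\nabla_t\ell,m)=0 .
$$

Write $\hat X=e^{-\Upsilon}X$. The conformal transformation law of the connection form reads
$$
g_0(\nabla^0_t\hat X,\hat Y)=g(\nabla_tX,Y)+d\Upsilon(X)\,g(v,Y)-d\Upsilon(Y)\,g(v,X).
$$
Apply it to the frame $(\hat\ell,\hat m,\hat e_i)$. The $(e_i,e_j)$ coefficients remain zero, and the $(\ell,e_i)$ and $(m,e_i)$ coefficients remain bounded. The remaining coefficient is
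$$
g_0(\nabla_t^0\hat\ell,\hat m)=d\Upsilon(\ell)-\frac E2\,d\Upsilon(m)=\frac{d}{dt}\Upsilon(\gamma(t))-E\,d\Upsilon(m).
$$
Its only possibly unbounded term is the derivative of a bounded function. We remove it by the bounded boost
$$
\ell_0=e^{-\Upsilon}\hat\ell,\qquad m_0=e^{\Upsilon}\hat m .
$$
Then $g_0(\nabla^0_t\ell_0,m_0)=-E\,d\Upsilon(m)$, so all connection coefficients of the frame $(\ell_0,m_0,\hat e_i)$ are bounded. The components of the velocity
$$
v=e^{2\Upsilon}\ell_0+\tfrac E2\,m_0
$$
are bounded too.

Replace $\ell_0,m_0$ by $(\ell_0\mp m_0)/\sqrt2$. This gives a curve in the orthonormal frame bundle of $g_0$ on which $\phi$ and $\omega$ are bounded. By b-completeness it converges as $t\to T$. Hence $|v|$ is bounded, a contradiction. ∎

By Theorem 1(b), b-completeness in Theorem 3 cannot be weakened to geodesic completeness when $n\ge3$.
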